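\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sm}{\mathbb{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}[1]{\big[\!\big[\,#1\,\big]\!\big]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\md}{md}

\title[The strong geometric lemma in metric spaces]{Uniformly rectifiable metric spaces: the strong geometric lemma and its sharp range of exponents}
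\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bate, Hyde and Schul characterized uniformly rectifiable metric spaces by the Bi-lateral Weak Geometric Lemma, and asked for a characterization by a square function. We give one, in every dimension. For an intrinsic bi-lateral $L^q$ version of the Jones $\beta$-number, an Ahlfors $n$-regular metric space is uniformly rectifiable if and only if the squared coefficients satisfy a Carleson condition, for any $q$ in the David--Semmes range $1\le q<2n/(n-2)$. For $n\geq 2$ we find all pairs of exponents for which such a characterization holds. The main tool is a Dorronsoro theorem for Lipschitz maps into arbitrary metric spaces. We also show that Tolsa's square function estimate for $\alpha$-numbers does not extend to metric spaces when $n\geq4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

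Uniform rectifiability is the quantitative form of rectifiability developed by David and Semmes \cite{DS91,DS93}. Its definition uses only distances and Hausdorff measure. Throughout, $(X,d)$ is a metric space and $\mu=\calH^n$.

\begin{defn}
The space $X$ is \textit{Ahlfors $n$-regular} if there is $C_0$ such that $C_0^{-1}r^n\le\mu(B(x,r))\le C_0r^n$ whenever $x\in X$ and $0<r<\diam X$. It is \textit{uniformly $n$-rectifiable} (UR) if in addition there are $\theta,L>0$ such that each of these balls meets, in measure at least $\theta r^n$, an $L$-Lipschitz image of a subset of $B(0,r)\subseteq\R^n$.
\end{defn}

\begin{defn}
A function $h\geq0$ on $X\times(0,\diam X)$ satisfies a \textit{Carleson condition} if there is $C$ such that
\[
\int_0^R\int_{B(x,R)}h(y,r)\,d\mu(y)\frac{dr}{r}\le CR^n\qquad\text{for all }x\in X,\ 0<R<\diam X.
\]
If $h$ is not known to be measurable, we use the upper integral.
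\end{defn}

For $E\subseteq\R^m$, let $\beta_q(x,r)$ be the $L^q$ average over $E\cap B(x,r)$ of $r^{-1}\dist(\cdot,V)$, minimized over $n$-planes $V$. These numbers originate with Jones \cite{Jon90}. We say that $q$ is in the \textit{David--Semmes range} if $1\le q<2n/(n-2)$, which is read as $1\le q<\infty$ for $n=2$ and as $1\le q\le\infty$ for $n=1$. The following is often called the strong geometric lemma.

\begin{thm}[\cite{DS91,DS93}]\label{t:DS}
Let $q$ be in the David--Semmes range. An Ahlfors $n$-regular set $E\subseteq\R^m$ is UR if and only if $\beta_q^2$ satisfies a Carleson condition.
\end{thm}

A metric space has no planes. By Kirchheim's theorem \cite{Kir94}, the natural models are the $n$-dimensional normed spaces. Bate, Hyde and Schul compare $B=B(x,r)$ with these through
\[
\xi(x,r)=\frac1r\inf\Big[\sup_{y,z\in B}\big|d(y,z)-\|\vp(y)-\vp(z)\|\big|+\sup_{\|u\|\le r}\dist_{\|\cdot\|}(u,\vp(B))\Big],
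\]
the infimum being over norms $\|\cdot\|$ on $\R^n$ and maps $\vp\colon B\to B_{\|\cdot\|}(0,r)$. Their \textit{Bi-lateral Weak Geometric Lemma} (BWGL) asks that the indicator of $\{\xi>\ve\}$ satisfy a Carleson condition for every $\ve>0$.

\begin{thm}[{\cite[Theorem A]{BHS23}}]\label{t:BHS}
For Ahlfors $n$-regular metric spaces, UR is equivalent to the BWGL.
\end{thm}

This gives no rate in $\ve$, and the introduction of \cite{BHS23} leaves open whether some variant of the $\beta$-numbers is square summable, as in Theorem \ref{t:DS}. The problem goes back at least to \cite{Sch07}. For $n=1$, summability characterizations are due to Hahlomaa \cite{Hah07}, Schul \cite{Sch07}, and F\"assler and Violo \cite{FV23}. The last two authors also obtained one, in terms of metric distortion, for Euclidean sets of any dimension \cite{FV25}. For general spaces with $n\geq2$, the later results known to us, such as \cite{Kra24,BHS26}, concern weak Carleson conditions.

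\subsection{New results}

We answer the question of \cite{BHS23}. The idea is to compare a point of $X$ with a point of a normed space by comparing their distance functions in $L^1$. Averaged distortion is familiar from M\'emoli's Gromov--Wasserstein distance \cite{Mem11}, and was brought to this subject in \cite{FV23}.

\begin{defn}\label{d:beta}
Let $B=B(x,r)$ with $0<r<\diam X$. A \textit{chart} on $B$ consists of a norm $\|\cdot\|$ on $\R^n$ and a Borel map $\vp\colon B\to B_{\|\cdot\|}(0,2r)$. Given a chart, $y\in X$ and $u\in\R^n$, put
\[
\delta(y,u)=\frac1r\fint_B\big|d(y,z)-\|u-\vp(z)\|\big|\,d\mu(z),\qquad\delta(X,u)=\inf_{y\in X}\delta(y,u).
\]
For $1\le q\le\infty$, let $b\beta_q(x,r)$ be the infimum over all charts of
\begin{equation}\label{e:beta}
\Big(\fint_B\delta(y,\vp(y))^q\,d\mu(y)\Big)^{1/q}+\Big(\fint_{B_{\|\cdot\|}(0,3r)}\delta(X,u)^q\,du\Big)^{1/q}.
\end{equation}
We say that $X$ satisfies the \textit{Bi-lateral Geometric Lemma} BGL$(p,q)$ if $b\beta_q^p$ satisfies a Carleson condition.
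\end{defn}

The first term in \eqref{e:beta} measures how far $X$ is from the normed space, and the second how far the normed space is from $X$.

\begin{thmx}\label{t:A}
Let $X$ be an Ahlfors $n$-regular metric space and let $q$ be in the David--Semmes range. Then $X$ is UR if and only if $b\beta_q^2$ satisfies a Carleson condition.
\end{thmx}

This is the case $p=2$ of the next theorem, which also shows that for $n\geq2$ neither the power $2$ nor the range of $q$ can be improved. Call $(p,q)$ \textit{admissible} if
\[
p\geq2\qquad\text{and}\qquad\frac1q>\frac1p-\frac1n.
\]

\begin{thmx}\label{t:B}
Let $0<p<\infty$ and $1\le q\le\infty$.
\begin{enumerate}
\item If $(p,q)$ is admissible, every UR space satisfies BGL$(p,q)$, with a constant depending only on $n,p,q$ and the UR constants.
\item Every Ahlfors $n$-regular space satisfying BGL$(p,q)$ is UR.
\item If $n\geq2$ and $(p,q)$ is not admissible, some UR space fails BGL$(p,q)$.
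\end{enumerate}
\end{thmx}

The substance lies in (1) and (3). Part (2) is a short deduction from Theorem \ref{t:BHS}.

\subsection{Quantitative metric differentiation}

The Carleson estimate in Theorem \ref{t:DS} rests on Dorronsoro's theorem \cite{Dor85} on affine approximation. We need an analogue for maps $f$ from $\R^n$ into a metric space. For $1\le q,\kappa\le\infty$ put
\[
\md_{q,\kappa}(x,r)=\frac1r\inf_N\Big(\fint_{B(x,r)}\Big(\fint_{B(x,r)}\big|d(f(y),f(z))-N(y-z)\big|^\kappa dz\Big)^{q/\kappa}dy\Big)^{1/q},
\]
where $N$ ranges over seminorms. Azzam and Schul \cite{AS14} proved a Carleson condition for the indicator of $\{\md_{\infty,\infty}>\ve\}$. Strengthening their result was proposed in \cite{BHS23} as a first step.

\begin{thmx}\label{t:C}
Let $f$ be a $1$-Lipschitz map from $\R^n$ into any metric space. Then $\md_{q,\kappa}^p$ satisfies a Carleson condition, with a constant depending only on $n,p,q$, in each of these cases:
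\begin{enumerate}
\item[(i)] $\kappa=1$ and $(p,q)$ is admissible;
\item[(ii)] $p=q=\kappa=2$;
\item[(iii)] $q=\kappa=\infty$, $n\geq2$ and $p>2n-1$.
\end{enumerate}
\end{thmx}

\subsection{The coefficients $\iota$, $\xi$ and $\alpha$}

Cases (ii) and (iii) give estimates for coefficients already in use. Up to normalization, the $L^2$ version of the $\iota$-number of \cite{FV23} is
\[
\iota(x,r)=\frac1r\inf\Big(\fint_B\fint_B\big|d(y,z)-\|\vp(y)-\vp(z)\|\big|^2d\mu(y)\,d\mu(z)\Big)^{1/2},
\]
where $B=B(x,r)$ and the infimum is over norms and Borel maps $\vp\colon B\to\R^n$.

\begin{thmx}\label{t:D}
If $X$ is UR, then $\iota^2$ satisfies a Carleson condition. If also $n\geq2$, so does $\xi^p$ for every $p>2n-1$. In particular, the Carleson constant in the BWGL is $O(\ve^{-p})$ for these $p$. There is a UR space in which $\xi^n$ does not satisfy a Carleson condition.
\end{thmx}

One might instead place $X$ and the normed space in a common metric space and measure distances there. This leads to the $\alpha$-numbers of Tolsa \cite{Tol09}, optimized over embeddings:
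\begin{equation}\label{e:alpha}
\alpha(x,r)=\frac1{r^{n+1}}\inf_{Z,V,c}\ \sup_f\Big|\int_Xf\,d\mu-c\int_Vf\,d\calH^n\Big|.
\end{equation}
Here $Z$ is a metric space containing isometric copies of $X$ and of an $n$-dimensional normed space $V$, $c\geq0$, and $f\colon Z\to\R$ is $1$-Lipschitz and vanishes outside $B_Z(x,r)$. Tolsa characterized Euclidean UR sets by a Carleson condition for the squares of his numbers. Krandel \cite{Kra24} characterized UR metric spaces by a weak Carleson condition for metric $\alpha$-numbers, and asked whether the strong condition also characterizes them. For the numbers \eqref{e:alpha}, the answer is no when $n\geq4$.

\begin{thmx}\label{t:E}
Let $n\geq2$. There is a translation invariant metric on $\R^n$, bi-Lipschitz equivalent to the Euclidean one, such that $\int_0^1\alpha(x,r)^p\frac{dr}r=\infty$ for all $x$ and all $0<p<(n+1)/2$.
\end{thmx}

The proof uses smallness of $\alpha$ only to know that $X$ and $V$ are close to each other on average. This explains why Definition \ref{d:beta} averages in $z$ instead of using an ambient space.

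\subsection{Other remarks}

Two exponents remain undetermined. For $\xi$, Theorem \ref{t:D} leaves the range $n<p\le2n-1$ open. We also do not know whether $\alpha^2$ satisfies a Carleson condition in all UR spaces of dimension $2$ or $3$.

\subsection{Structure of the paper and outline of the proof of Theorem \ref{t:B}}

Section \ref{s:prelim} contains preliminaries. In Section \ref{s:Dor} we prove Theorem \ref{t:C}. We embed the target in a Banach space and mollify the map. The norm of a directional derivative of the mollified map increases on average as the scale decreases. This monotonicity comes from Bourgain's proof of his discretization theorem \cite{Bou87}. Square function estimates for affine approximation need uniform convexity of the target, as in \cite{HN19}, but the norms of the derivatives are real numbers and can be estimated without it. Monotonicity also shows that straight segments are nearly shortest paths on average. The key step is to deduce that the gradient in $y$ of the distance between the images of $y$ and $z$ is an approximate subgradient, at $y-z$, of the local seminorm. A lemma on convex functions of one variable then controls almost a full derivative of the error in $L^2_yL^1_z$. Sobolev embedding gives the David--Semmes range.

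Section \ref{s:forward} transfers these estimates to UR spaces. It follows the big pieces scheme of \cite[Part IV]{DS93}, which is also used in \cite{BHS23}. Section \ref{s:converse} proves the converse. The examples are in Section \ref{s:examples}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Balls are closed. We write $|\cdot|$ for the Euclidean norm and for Lebesgue measure, $\be_i$ for the coordinate vectors, and $I_t=[-t,t]^n$. An $L^\infty$ average is an essential supremum. Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$, the exponents, and the regularity and UR constants.

The function $\delta$ is $r^{-1}$-Lipschitz in each variable. By Jensen's inequality $b\beta_q$ is non-decreasing in $q$. Taking $\vp=0$ shows that $b\beta_q\lesssim1$.

\begin{rem}\label{r:xi}
Suppose $\vp\colon B(x,r)\to(\R^n,\|\cdot\|)$ sends $x$ to $0$ and changes distances by at most $\ve r$, and every $u$ with $\|u\|\le(1-\ve)r$ lies within $\ve r$ of its image. Then $\xi(x,r)\lesssim\ve$. Indeed, the radial retraction onto $B_{\|\cdot\|}(0,r)$ moves each image point by at most $\ve r$.
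\end{rem}

\subsection{Christ--David cubes and big pieces}

Let $X$ be Ahlfors $n$-regular. We use a system $\calD$ of Christ--David cubes as in \cite[Lemma 2.6.1]{BHS23}. It consists of nested partitions of $X$. A cube $Q$ of generation $k$ has $\ell(Q)=5\cdot1000^{-k}$ and satisfies $B(x_Q,\ell(Q)/500)\subseteq Q\subseteq B(x_Q,\ell(Q))$. We keep only the cubes with $\ell(Q)\le1000\diam X$.

\begin{lem}[{\cite[Lemma IV.1.12]{DS93}, \cite[Lemma 4.2.8]{BHS23}}]\label{l:JN}
Let $a\colon\calD\to[0,\infty)$ and $M,\eta>0$. Suppose that each $Q_0\in\calD$ contains a set of measure at least $\eta\ell(Q_0)^n$ whose points $w$ satisfy $\sum_{w\in Q\subseteq Q_0}a(Q)\le M$. Then $\sum_{Q\subseteq Q_0}a(Q)\ell(Q)^n\lesssim_{M,\eta}\ell(Q_0)^n$ for all $Q_0\in\calD$.
\end{lem}

\begin{thm}[{\cite[Corollary 1.2]{Sch09}; see \cite[Section 1.2]{BHS23}}]\label{t:BPBI}
If $X$ is UR, there are $\theta>0$ and $L\geq1$ such that each ball of radius $r<\diam X$ contains a set $\Sigma$ with $\mu(\Sigma)\geq\theta r^n$ which admits an $L$-bi-Lipschitz map $g\colon\Sigma\to\R^n$.
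\end{thm}

Since $g$ extends by continuity, we may take $\Sigma$ closed.

\subsection{Whitney balls}\label{s:whitney}

Let $Y$ be Ahlfors $n$-regular and $R>0$. Let $S\subseteq Y$ be closed and non-empty with $\diam S\le R$, and put $\sigma=\dist(\cdot,S)$. The $5r$-covering lemma gives countably many points $y_i$, with $0<\sigma_i:=\sigma(y_i)\le R$, such that the balls $B(y_i,\sigma_i/10)$ are disjoint and the balls $B_i=B(y_i,\sigma_i/2)$ cover $\{0<\sigma\le R\}$. On $B_i$ we have $\sigma_i/2\le\sigma\le2\sigma_i$. For $w\in S$ and $0<t\le R$ put
\[
\mathfrak d_{S,q}(w,t)=\frac1t\Big(\frac1{t^n}\int_{B(w,t)}\sigma^q\,d\calH^n\Big)^{1/q}.
\]

\begin{lem}\label{l:dist}
If $(p,q)$ is admissible and $q\geq p$, then
\[
\int_S\int_0^R\mathfrak d_{S,q}(w,t)^p\frac{dt}t\,d\calH^n(w)\lesssim R^n.
\]
\end{lem}

\begin{proof}
Let $\lambda=p(1+n/q)$, so that $\lambda>n$. Since $p/q\le1$, we have $\mathfrak d_{S,q}(w,t)^p\lesssim\sum(\sigma_i/t)^\lambda$, summed over those $B_i$ which meet $B(w,t)$. For such $i$, both $\sigma_i$ and $d(w,y_i)$ are at most $2t$. The integral is therefore at most a constant times
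\[
\sum_i\int_{\sigma_i/2}^\infty t^n\Big(\frac{\sigma_i}t\Big)^\lambda\frac{dt}t\lesssim\sum_i\sigma_i^n\lesssim R^n.\qedhere
\]
\end{proof}

\section{A Dorronsoro theorem for maps into metric spaces}\label{s:Dor}

\subsection{Main result}

Let $F$ be a Lipschitz map from $\R^n$ into a real Banach space. For $k\in\mathbb Z$ let $r_k=4^{-k}$, and let $\omega_k$ be the uniform probability measure on $I_{60r_k}$. For $k<l\le\infty$, let $\omega_{k,l}$ be the convolution of the $\omega_i$ with $k\le i<l$. It is symmetric and supported in $I_{80r_k}$. Its density equals $(120r_k)^{-n}$ on $I_{40r_k}$, because the factors after the first have total support in $I_{20r_k}$.

Put $F_k=\omega_{k,\infty}*F$ and $F_\infty=F$. The density of $\omega_{k,\infty}$ is Lipschitz, so $F_k$ is $C^1$. Also $F_k=\omega_{k,l}*F_l$. Define seminorms by
\[
N_k(x,v)=\|\partial_vF_k(x)\|,\qquad N_{x,r}=N_k(x,\cdot)\quad\text{for }r_{k+1}<r\le r_k.
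\]
Let $\mathfrak m_{q,\kappa}(x,r)$ be defined like $\md_{q,\kappa}(x,r)$ for the map $F$, but with the particular seminorm $N_{x,r}$ in place of the infimum. Every metric space embeds isometrically in a Banach space, so the following implies Theorem \ref{t:C}.

\begin{prop}\label{p:Dor}
If $F$ is $1$-Lipschitz, then in each case of Theorem \ref{t:C}
\[
\int_0^R\int_{B(a,R)}\mathfrak m_{q,\kappa}(x,r)^p\,dx\frac{dr}r\lesssim R^n\qquad\text{for all }a\in\R^n,\ R>0.
\]
\end{prop}

By translating and rescaling by a power of $4$, it suffices to treat $a=0$ and $R=1$. Only the restriction of $F$ to $I_{82}$ then matters. After subtracting $F(0)$, multiplying by a cutoff and dividing by a constant, we may assume that $F$ is $1$-Lipschitz and supported in $I_{83}$.

For $k\geq0$ and $x\in\R^n$ we rescale to unit size, and suppress $k$ and $x$ from the notation. Write $N=N_k(x,\cdot)$. For $1\le j\le\infty$ put
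\begin{gather*}
H_j(y)=r_k^{-1}F_{k+j}(x+r_ky),\qquad\rho_j(y,z)=\|H_j(y)-H_j(z)\|,\\
G_j(y,z)=\rho_j(y,z)-N(y-z),\qquad G=G_\infty.
\end{gather*}
Each $G_j$ is symmetric and $2$-Lipschitz in each variable, and $|G-G_j|\lesssim4^{-j}$. For finite $j$, let $\E$ denote integration in $y$ against $\omega_{0,j}$, and put
\begin{gather*}
M_j(y,v)=\|\partial_vH_j(y)\|=N_{k+j}(x+r_ky,v),\\
u_j(y,v)=M_j(y,v)-N(v),\qquad D_j(v)=\E\,u_j(y,v).
\end{gather*}
Since $\partial_vF_k(x)=\E\,\partial_vH_j(y)$, we have $D_j\geq0$. Also $\int_{I_{40}}h\lesssim\E h$ for all $h\geq0$.

Fix a large ball $K$, depending only on $n$, such that these quantities vanish when $x\notin K$ and $y,z\in I_{80}$. Fix also an integer $k_0$, on which no implicit constant will depend. For a quantity $a=a(k,x)$ write
\[
\Sm[a]=\sum_{k=0}^{k_0}\int_Ka(k,x)\,dx,\qquad\br{a}=\Sm[a^2]^{1/2}.
\]
The second expression is an $L^2$ norm, so Minkowski's inequality applies to it. To prove Proposition \ref{p:Dor} we must show that
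\begin{equation}\label{e:goal}
\Sm\big[\|G\|^p_{L^q_yL^\kappa_z(I_1\times I_1)}\big]\lesssim1.
\end{equation}

For a function $H$ on $\R^n\times\R^n$ and $1\le i\le n$, we use the mixed norm
\[
\|H\|_{i,t}^2=\int_{I_t}\int_{[-t,t]^{n-1}}\Big(\int_{-t}^t|H(y,v)|\,dv_i\Big)^2dv'\,dy,
\]
where $v'$ denotes the coordinates of $v$ other than $v_i$. We also write
\[
\Delta_{s,i}H(y,v)=H(y,v+s\be_i)-H(y,v),\qquad A_{s,i}H(y,z)=\fint_0^sH(y,z-t\be_i)\,dt.
\]

\subsection{Oscillation of the seminorms}

\begin{lem}\label{l:osc}
For $j\geq1$ and $v\in I_{40}$,
\begin{equation}\label{e:osc1}
\Sm[D_j(v)]\lesssim j\qquad\text{and}\qquad\Sm[\E\,u_j(y,v)^2]\lesssim j.
\end{equation}
Moreover, if $s=2^{-m}$ with $m\geq0$ an integer, then
\begin{equation}\label{e:osc2}
\br{\|s^{-1}\Delta_{s,i}u_j\|_{i,20}}\lesssim j^{1/2}(m+1)^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
Suppose $0\le h_l\le A$ and $h_l(x)=0$ whenever $N_l(x,\cdot)=0$. Translation invariance of Lebesgue measure gives
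\begin{equation}\label{e:tel}
\Sm\big[\E h_{k+j}(x+r_ky)-h_k(x)\big]=\sum_{k=0}^{k_0}\Big(\int h_{k+j}-\int h_k\Big)\lesssim jA.
\end{equation}
Taking $h_l=N_l(\cdot,v)$ proves the first part of \eqref{e:osc1}. For the second, take $h_l=N_l(\cdot,v)^2$ and note that $\E u_j^2=\E M_j^2-N^2-2ND_j\le\E M_j^2-N^2$.

Now drop $i$ from $\Delta_{s,i}$. For $v\in I_{20}$ consider the second differences $Y=\Delta_s^2N(v)$ and $\tilde Y=\Delta_s^2M_j(y,v)$. The seminorms are convex and $1$-Lipschitz, so $Y$ and $\tilde Y$ lie in $[0,2s]$, and each has integral at most $2s^2$ in $v_i$. Also $\E\tilde Y-Y\geq-2D_j(v+s\be_i)$.

Let $\chi(t)=(t+s^2)\log(1+t/s^2)$. On $[0,2s]$ we have $0\le\chi,\chi'\lesssim m+1$ and $\chi''(t)=1/(t+s^2)$. By Taylor's theorem,
\[
\E\frac{(\tilde Y-Y)^2}{2(Y+\tilde Y+s^2)}\le\E\chi(\tilde Y)-\chi(Y)+C(m+1)D_j(v+s\be_i).
\]
By \eqref{e:tel} and \eqref{e:osc1}, applying $\Sm$ to the right-hand side gives $O(j(m+1))$. Since $\int_{-20}^{20}(Y+\tilde Y+s^2)\,dv_i\lesssim s^2$, the Cauchy--Schwarz inequality in $v_i$ yields
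\[
\br{\|\Delta_s^2u_j\|_{i,20}}\lesssim s\,j^{1/2}(m+1)^{1/2}.
\]
Finally $\Delta_{2s}=2\Delta_s+\Delta_s^2$, so, as in Marchaud's inequality,
\[
s^{-1}\Delta_s=\Delta_1-\sum_{l=1}^m2^{l-1}\Delta^2_{2^{-l}}.
\]
The term $\Delta_1u_j$ is controlled by \eqref{e:osc1}, and \eqref{e:osc2} follows.
\end{proof}

\subsection{Straight segments and the gradient of the distance}

The excess of the segment from $z$ to $y$ is
\[
E_j(y,z)=\int_0^1M_j(z+t(y-z),y-z)\,dt-\rho_j(y,z)\geq0.
\]

\begin{lem}\label{l:seg}
For each $v$ there is a continuous $\theta_v\geq0$ on $\R^n$ with $\E\theta_v=D_j(v)$ and
\begin{equation}\label{e:seg1}
|G_j(z+Tv,z)|\le\int_0^T\big(|u_j(z+tv,v)|+\theta_v(z+tv)\big)dt
\end{equation}
for all $z$ and all $T>0$. Furthermore,
\begin{equation}\label{e:seg2}
\Sm\Big[\int_{I_{20}^2}E_j\Big]\lesssim j\qquad\text{and}\qquad\br{\|G_j\|_{L^2(I_{20}^2)}}\lesssim j^{1/2}.
\end{equation}
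\end{lem}

\begin{proof}
Choose a linear functional $\lambda$ of norm at most $1$ with $\lambda(\partial_vF_k(x))=N(v)$, and put $\theta_v(y)=M_j(y,v)-\lambda(\partial_vH_j(y))$. Then $\theta_v\geq0$ and $\E\theta_v=D_j(v)$. Since $\rho_j(y,z)\geq\lambda(H_j(y)-H_j(z))$,
\[
E_j(z+Tv,z)\le\int_0^T\theta_v(z+tv)\,dt.
\]
Together with the identity
\[
G_j(z+Tv,z)=\int_0^Tu_j(z+tv,v)\,dt-E_j(z+Tv,z),
\]
this gives \eqref{e:seg1}. Taking $T=1$ and integrating first in $z$ and then in $v$, we get $\int_{I_{20}^2}E_j\lesssim\int_{I_{40}}D_j(v)\,dv$. Now \eqref{e:seg2} follows from \eqref{e:osc1}, the identity above, and the bound $E_j^2\lesssim E_j$ on $I_{20}^2$.
\end{proof}

The next lemma says that approximate subgradients are close to the derivative in $L^1$. No smoothness is needed.

\begin{lem}\label{l:convex}
Let $\phi\colon\R\to\R$ be convex and $1$-Lipschitz, and let $J$ be a bounded interval. Suppose $P\colon J\to[-1,1]$ and $e\colon J\to[0,\infty)$ are measurable, and that for almost every $t\in J$
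\[
\phi(t')\geq\phi(t)+P(t)(t'-t)-e(t)\qquad\text{for all }t'\in\R.
\]
Then $\big(\int_J|P-\phi'|\big)^2\le16\int_Je$.
\end{lem}

\begin{proof}
Since $\phi'$ is non-decreasing, optimizing over $t'\geq t$ gives
\[
e(t)\geq\int_t^\infty(P(t)-\phi'(t'))_+\,dt'=\int_{-1}^{P(t)}|\{t'>t:\phi'(t')<\lambda\}|\,d\lambda.
\]
Let $J_\lambda=\{t\in J:\phi'(t)<\lambda<P(t)\}$. The set on the right contains $J_\lambda\cap(t,\infty)$. By Fubini's theorem and the Cauchy--Schwarz inequality,
\[
\int_Je\geq\frac12\int_{-1}^1|J_\lambda|^2d\lambda\geq\frac14\Big(\int_{-1}^1|J_\lambda|\,d\lambda\Big)^2=\frac14\Big(\int_J(P-\phi')_+\Big)^2.
\]
The negative part is treated by reflection.
\end{proof}

\begin{lem}\label{l:key}
For $j\geq1$, $s=2^{-m}\le1$ and $1\le i\le n$,
\[
\br{\|\partial_{y_i}A_{s,i}G_j\|_{i,5}}\lesssim j^{1/2}(m+1)^{3/2}.
\]
\end{lem}

\begin{proof}
For each $z$, the gradient $P(y,z)=\nabla_y\rho_j(y,z)$ exists for almost every $y$. By the triangle inequality, $P(y,z)\cdot w\le M_j(y,w)\le|w|$ for all $w$. Write $v=y-z$ and put
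\[
e(y,z)=M_j(y,v)-P(y,z)\cdot v\geq0.
\]
Then for all $w$,
\begin{equation}\label{e:sub}
M_j(y,v+w)\geq P(y,z)\cdot(v+w)=M_j(y,v)+P(y,z)\cdot w-e(y,z).
\end{equation}

We first bound $e$. Fix $z\in I_6$. For almost every $y$, the function $\rho_j(\cdot,z)$ is differentiable at almost every point of the segment from $z$ to $y$, and integrating along the segment gives
\[
E_j(y,z)=\int_0^1e(z+t(y-z),z)\frac{dt}t.
\]
For $1/2\le t\le1$, the map $y\mapsto z+t(y-z)$ has Jacobian at most $1$, and the image of $I_{20}$ contains $I_6$. Hence $\int_{I_6^2}e\le2\int_{I_{20}^2}E_j$.

Let $R(y,z)=P_i(y,z)-(\partial_{v_i}M_j)(y,y-z)$. Fix $y$ and all coordinates of $z$ except $z_i$. By \eqref{e:sub}, Lemma \ref{l:convex} applies to the function $v_i\mapsto M_j(y,v)$. Integrating its conclusion in the remaining variables,
\[
\|R\|_{i,6}^2\le16\int_{I_6^2}e\le32\int_{I_{20}^2}E_j.
\]
Finally $\partial_{y_i}G_j(y,z)=R(y,z)+(\partial_{v_i}u_j)(y,y-z)$ almost everywhere, so
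\[
\partial_{y_i}A_{s,i}G_j(y,z)=A_{s,i}R(y,z)+s^{-1}(\Delta_{s,i}u_j)(y,y-z).
\]
Since $\|A_{s,i}R\|_{i,5}\le\|R\|_{i,6}$, the lemma follows from \eqref{e:seg2} and \eqref{e:osc2}.
\end{proof}

\subsection{Removing the mollification}

Lemma \ref{l:key} involves two smoothings, with parameters $s$ and $j$. We now show that each costs only a positive power of its scale.

\begin{lem}\label{l:mod}
For $j\geq1$ and $h\in\R^{2n}$ with $|h|_\infty\le1/2$,
\[
\br{\|G_j(\cdot+h)-G_j\|_{L^2(I_2^2)}}\lesssim j^{1/2}|h|^{1/4}.
\]
\end{lem}

\begin{proof}
Put
\[
W(t,s)=\max_i\sup_{|\tau|\le s}\br{\|G_j(y+\tau\be_i,z)-G_j(y,z)\|_{L^2(I_t^2)}}.
\]
Since $G_j$ is symmetric, $W$ controls translations in $z$ as well. Changing one coordinate at a time, we see that it suffices to prove $W(3,s)\lesssim j^{1/2}s^{1/4}$ for $s=2^{-m}\le1/2$.

Suppose $t+s\le4$. Let $s'=s/64$ and $\tilde G=A_{s',i}A_{s',i}G_j$. By Minkowski's inequality,
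\[
\br{\|G_j-\tilde G\|_{L^2(I_{t+s}^2)}}\le W(t+s,s/32).
\]
By Young's inequality in $z_i$,
\[
\|\partial_{y_i}\tilde G\|_{L^2(I_4^2)}\le(s')^{-1/2}\|\partial_{y_i}A_{s',i}G_j\|_{i,5}.
\]
Using Lemma \ref{l:key} and $s^{1/2}(m+7)^{3/2}\lesssim s^{1/4}$, we obtain
\[
W(t,s)\le2W(t+s,s/32)+Cj^{1/2}s^{1/4}.
\]
Iterate this from $t=3$; the first argument stays below $4$. As $G_j$ is Lipschitz, $W(4,s)\le C(k_0)s$, so the remainder after $l$ steps is at most $C(k_0)16^{-l}$ and tends to zero. The other terms form a geometric series with ratio $2\cdot32^{-1/4}<1$.
\end{proof}

\begin{lem}\label{l:remove}
For $j\geq4$ we have $\br{\|G-G_j\|_{L^2(I_2^2)}}\lesssim2^{-j/4}$.
\end{lem}

\begin{proof}
Let $TH(y,z)=\int H(y+h,z+h)\,d\omega_j(h)$. This operator fixes $N(y-z)$, so
\[
G_{j+1}-G_j=(G_{j+1}-TG_{j+1})+J,\qquad J=T\rho_{j+1}-\rho_j.
\]
By Lemma \ref{l:mod}, $\br{\|G_{j+1}-TG_{j+1}\|_{L^2(I_2^2)}}\lesssim j^{1/2}2^{-j/2}$.

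Since $H_j=\omega_j*H_{j+1}$, we have $0\le J\lesssim4^{-j}$. For $y,z\in I_2$, translation invariance in $x$ gives $\Sm[J(y,z)]=\Sm[\rho_{j+1}(y,z)-\rho_j(y,z)]$. With $v=y-z$,
\[
\rho_{j+1}(y,z)-\rho_j(y,z)\le\int_0^1(M_{j+1}-M_j)(z+tv,v)\,dt+E_j(y,z).
\]
Applying $\Sm$ to the integral gives $\sum_k\int(N_{k+j+1}-N_{k+j})(x,v)\,dx\lesssim1$. So \eqref{e:seg2} implies $\Sm[\int_{I_2^2}J]\lesssim j$, and hence $\br{\|J\|_{L^2(I_2^2)}}\lesssim j^{1/2}2^{-j}$. Now sum these bounds over all indices from $j$ on.
\end{proof}

\subsection{Proof of Proposition \ref{p:Dor}}

\begin{proof}[Case (ii)]
By \eqref{e:seg2} and Lemma \ref{l:remove} with $j=4$,
\begin{equation}\label{e:L2}
\br{\|G\|_{L^2(I_1^2)}}\lesssim1.
\end{equation}
This is \eqref{e:goal}.
\end{proof}

\begin{proof}[Case (i)]
We may assume $q\geq p$. Let $\Gamma(y)=\int_{I_1}|G(y,z)|\,dz$, a bounded Lipschitz function on $I_1$. We claim that for $m\geq0$ and $|h|_\infty\le2^{1-m}$,
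\begin{equation}\label{e:Gamma}
\br{\|\Gamma(\cdot+h)-\Gamma\|_{L^2(I_1\cap(I_1-h))}}\lesssim2^{-m}(m+1)^2.
\end{equation}
It suffices to treat $h$ parallel to some $\be_i$. Take $j=4m+4$, $s=2^{-j}$ and $\tilde G=A_{s,i}G_j$. By Lemmas \ref{l:mod} and \ref{l:remove},
\[
\br{\|G-\tilde G\|_{L^2(I_1^2)}}\lesssim2^{-m}(m+1)^{1/2}.
\]
The $L^2$ norm in \eqref{e:Gamma} is at most a constant times $\|G-\tilde G\|_{L^2(I_1^2)}+|h|\,\|\partial_{y_i}\tilde G\|_{i,5}$. So the claim follows from Lemma \ref{l:key}.

Divide $I_1$ into cubes of side $2^{1-m}$, let $\Gamma_m$ be obtained by averaging $\Gamma$ over each cube, and put $d_m=\Gamma_{m+1}-\Gamma_m$. Then $\|d_m\|_\infty\lesssim2^{-m}$ and
\[
\|d_m\|_2^2\le\|\Gamma-\Gamma_m\|_2^2\lesssim\fint_{|h|_\infty\le2^{1-m}}\|\Gamma(\cdot+h)-\Gamma\|^2_{L^2(I_1\cap(I_1-h))}\,dh.
\]
Thus $a_m=2^m\|d_m\|_2$ satisfies $\Sm[a_m^2]\lesssim(m+1)^4$. Let $\gamma=1-n(1/p-1/q)$, which is positive by admissibility. Since $d_m$ is constant on cubes of side $2^{-m}$,
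\[
\|d_m\|_q\lesssim2^{m(1-\gamma)}\|d_m\|_p\le2^{m(1-\gamma)}\|d_m\|_\infty^{1-2/p}\|d_m\|_2^{2/p}\lesssim2^{-\gamma m}a_m^{2/p}.
\]
By H\"older's inequality, $\|\Gamma\|_q^p\lesssim\Gamma_0^p+\sum_m2^{-\gamma m}a_m^2$. As $\Gamma_0^p\lesssim\|G\|_{L^2(I_1^2)}^2$, applying $\Sm$ and \eqref{e:L2} gives \eqref{e:goal}.
\end{proof}

\begin{proof}[Case (iii)]
Let $0<\ve\le1$. Choose $j\geq1$ so that $s=4^{-j}$ is comparable to $\ve$ and $s/\ve$ is a sufficiently small constant. Suppose $|G(y,z)|>\ve$ for some $y,z\in I_1$. Write $y-z=Tw$ with $|w|_\infty=1$ and $0<T\le2$. After exchanging $y$ and $z$ and relabelling coordinates, we may assume $w_1=1$. Put
\[
V=\{\lambda\tilde w:1\le\lambda\le2,\ \tilde w_1=1,\ |\tilde w-w|_\infty\le s\}.
\]
Then $|V|\sim s^{n-1}$, and lines parallel to $\be_2$ meet $V$ in length at most $4s$.

Let $v'$ denote the coordinates of $v$ other than $v_2$, and put
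\[
U(a,v')=\int_{-20}^{20}\big(|u_j(a,v)|+s^{-1}|\Delta_{s,2}u_j(a,v)|\big)dv_2.
\]
The function $\fint_0^su_j(a,v+t\be_2)\,dt$ is within $2s$ of $u_j$, and its derivative in $v_2$ is $s^{-1}\Delta_{s,2}u_j$. Therefore $|u_j(a,v)|\le2s+U(a,v')$ for $v\in V$.

If $v=\lambda\tilde w\in V$ and $\tilde z\in z+I_s$, then $|G_j(\tilde z+T\lambda^{-1}v,\tilde z)|\geq\ve/2$. By \eqref{e:seg1},
\[
\frac\ve4\le\int_0^2\big(U(\tilde z+tv,v')+\theta_v(\tilde z+tv)\big)dt.
\]
Average over $\tilde z$. The right-hand side becomes an integral against a measure on $I_{20}$ of mass $2$ and density $O(s^{1-n})$. Hence
\[
\ve\lesssim s^{(1-n)/2}\|U(\cdot,v')\|_{L^2(I_{20})}+s^{1-n}D_j(v),
\]
and so $\ve^{n+1}\lesssim\|U(\cdot,v')\|^2_{L^2(I_{20})}+\ve D_j(v)$. Integrating over $V$ gives
\[
\ve^{2n-1}\lesssim\|u_j\|^2_{L^2(I_{20}^2)}+\sum_{i=1}^n\|s^{-1}\Delta_{s,i}u_j\|_{i,20}^2+\int_{I_{40}}D_j(v)\,dv.
\]
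By Lemma \ref{l:osc}, applying $\Sm$ to the indicator of $\{\sup_{I_1^2}|G|>\ve\}$ gives at most $C\ve^{1-2n}\log^4(2/\ve)$. Since $G$ is bounded on $I_1^2$, summing over dyadic $\ve$ proves \eqref{e:goal} for $p>2n-1$.
\end{proof}

\section{UR implies BGL}\label{s:forward}

\subsection{Main result}

We prove Theorem \ref{t:B} (1) and the positive part of Theorem \ref{t:D} together. In cases (i), (ii) and (iii) of Theorem \ref{t:C}, let $b$ denote $b\beta_q$, $\iota$ and $\xi$ respectively. In case (i) we may assume $q\geq p$. Then Lemma \ref{l:dist} applies in all three cases. For $Q\in\calD$, let $b(Q)$ be the supremum of $b(x,r)$ over $x\in Q$ and $\ell(Q)/1000<r\le\ell(Q)$ with $r<\diam X$.

\begin{prop}\label{p:forward}
If $X$ is UR, then $\sum_{Q\subseteq Q_0}b(Q)^p\ell(Q)^n\lesssim\ell(Q_0)^n$ for all $Q_0\in\calD$.
\end{prop}

Every ball is covered by boundedly many cubes of comparable size, so this gives the Carleson condition for $b^p$.

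Fix $Q_0$. By Theorem \ref{t:BPBI} there are a closed set $\Sigma\subseteq Q_0$ with $\mu(\Sigma)\gtrsim\ell(Q_0)^n$ and an $L$-bi-Lipschitz map $g\colon\Sigma\to\R^n$. Put $R=100L\ell(Q_0)$, $S=\overline{g(\Sigma)}$ and $\sigma=\dist(\cdot,\Sigma)$.

Embed $X$ isometrically in $\ell^\infty(X)$, and extend $g^{-1}$ coordinatewise to an $L$-Lipschitz map $f\colon\R^n\to\ell^\infty(X)$. Let $F(a)=(f(a),a/L)$, where the product $\ell^\infty(X)\times\R^n$ carries the maximum of the two norms. Then $F$ is $L$-Lipschitz and
\begin{equation}\label{e:F}
\|F(g(y))-F(g(z))\|=d(y,z)\qquad\text{for }y,z\in\Sigma.
\end{equation}
Because of the second component, the seminorms of Section \ref{s:Dor} satisfy $|v|/L\le N_{a,t}(v)\le L|v|$. In particular they are norms.

\subsection{Spreading the measure}

Projecting $\mu$ to $\Sigma$ may produce a singular measure, which the averages in Proposition \ref{p:Dor} do not see. We avoid this with a version of the standard argument that Carleson families are sparse.

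\begin{lem}\label{l:spread}
There are a Borel map $\pi\colon\{\sigma\le R\}\to\Sigma$ and probability measures $\nu_y$ on $\R^n$, for $\sigma(y)\le R$, such that
\[
d(y,\pi(y))\le5\sigma(y),\qquad\supp\nu_y\subseteq B(g(\pi(y)),2\sigma(y)),
\]
and $\int_{\{\sigma\le R\}}\nu_y\,d\mu(y)$ is at most a constant times Lebesgue measure.
\end{lem}

\begin{proof}
For $y\in\Sigma$, let $\pi(y)=y$ and let $\nu_y$ be the point mass at $g(y)$. This part of the integral has bounded density because $g$ is bi-Lipschitz.

Take the balls $B_i$ of Section \ref{s:whitney} for $\Sigma$, and partition $\{0<\sigma\le R\}$ into Borel sets $W_i\subseteq B_i$. Choose $y_i'\in\Sigma$ with $d(y_i,y_i')\le2\sigma_i$, and let $V_i=B(g(y_i'),\sigma_i)$. If $V_j$ meets $V_i$ and $\sigma_j\le\sigma_i$, then $d(y_i,y_j)\lesssim\sigma_i$. The balls $B(y_j,\sigma_j/10)$ are disjoint, so the sum of $|V_j|$ over these $j$ is $O(|V_i|)$. Hence, for a large constant $M$, the set
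\[
V_i'=\big\{a\in V_i:\#\{j:\sigma_j\le\sigma_i,\ a\in V_j\}\le M\big\}
\]
has measure at least $|V_i|/2$. No point lies in $M+1$ of the sets $V_i'$, as one sees by considering the one with the largest $\sigma_i$. For $y\in W_i$, let $\pi(y)=y_i'$ and let $\nu_y$ be uniform on $V_i'$. Since $\mu(W_i)\lesssim|V_i'|$, all the assertions follow.
\end{proof}

\subsection{Proof of Proposition \ref{p:forward}}

For $w\in\Sigma$ and $0<t\le R$ put
\[
\calE(w,t)=\mathfrak m_{q,\kappa}(g(w),t)+\mathfrak d_{\Sigma,q}(w,t)+\mathfrak d_{S,q}(g(w),t).
\]

\begin{lem}\label{l:compare}
If $Q\subseteq Q_0$, $w\in Q\cap\Sigma$ and $50L\ell(Q)\le t\le100L\ell(Q)$, then $b(Q)\lesssim\calE(w,t)$.
\end{lem}

\begin{proof}
Let $B=B(x,r)$ be a ball in the definition of $b(Q)$, so $r\sim t$ and $B\subseteq B(w,3\ell(Q))$. Let $\calE$ be any number greater than $\calE(w,t)$. Write $N=N_{g(w),t}$, $B^*=B(g(w),t)$ and $\psi=g\circ\pi$, and put
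\[
\vp=\psi-\psi(x),\qquad G(a,a')=t^{-1}\big(\|F(a)-F(a')\|-N(a-a')\big).
\]
The ball $B^*$ contains $\psi(x)+B_N(0,3r)$ and the support of $\nu_z$ for each $z\in B$.

By \eqref{e:F} and Lemma \ref{l:spread}, if $y'\in\Sigma$, $a\in\R^n$, $z\in B$ and $a'\in\supp\nu_z$, then
\begin{equation}\label{e:c1}
|d(y',z)-N(a-\psi(z))|\lesssim t|G(a,a')|+|a-g(y')|+\sigma(z).
\end{equation}
If $y\in B$ and $a\in\supp\nu_y$, taking $y'=\pi(y)$ gives
\begin{equation}\label{e:c2}
|d(y,z)-N(\vp(y)-\vp(z))|\lesssim t|G(a,a')|+\sigma(y)+\sigma(z).
\end{equation}

\textit{Case (i).} As $b\beta_q\lesssim1$, we may assume that $\calE$ is small. The functions $G$ and $\sigma/t$ are $O(1/t)$-Lipschitz and small on average, so they are uniformly small on $B^*\times B^*$ and $B$ respectively. By \eqref{e:c2}, $\vp(B)\subseteq B_N(0,2r)$. Thus $(N,\vp)$ is a chart.

Let $\Gamma(a)=\fint_{B^*}|G(a,a')|\,da'$. Integrate \eqref{e:c1} and \eqref{e:c2} against $d\nu_z(a')\,d\mu(z)$, and in the first take the infimum over $y'$. By Lemma \ref{l:spread},
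\begin{align*}
\delta(X,a-\psi(x))&\lesssim\Gamma(a)+t^{-1}\dist(a,S)+\calE&&\text{for }a\in B^*,\\
\delta(y,\vp(y))&\lesssim\Gamma(a)+t^{-1}\sigma(y)+\calE&&\text{for }y\in B,\ a\in\supp\nu_y.
\end{align*}
Take $L^q$ averages, with respect to $da$ and $d\nu_y(a)\,d\mu(y)$ respectively. Using Lemma \ref{l:spread} once more, we get $b\beta_q(x,r)\lesssim\calE$.

\textit{Case (ii).} Square \eqref{e:c2} and integrate against $d\nu_y(a)\,d\mu(y)\,d\nu_z(a')\,d\mu(z)$.

\textit{Case (iii).} By \eqref{e:c2}, $\vp$ changes distances by $O(\calE r)$. Let $N(u)\le(1-C\calE)r$ and put $a=u+\psi(x)$. There is $y'\in\Sigma$ with $|a-g(y')|\le\calE t$. If $C$ is large, \eqref{e:c1} with $z=x$ shows that $y'\in B$. Also $N(u-\vp(y'))\lesssim\calE r$. Now apply Remark \ref{r:xi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:forward}]
The ranges of $t$ in Lemma \ref{l:compare} are disjoint for distinct generations. Also $g$ pushes $\mu|_\Sigma$ forward to a measure on $S$ of bounded density. By Proposition \ref{p:Dor} for $F/L$, and Lemma \ref{l:dist} in $X$ and in $\R^n$,
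\[
\int_\Sigma\sum_{w\in Q\subseteq Q_0}b(Q)^p\,d\mu(w)\lesssim\int_\Sigma\int_0^R\calE(w,t)^p\frac{dt}t\,d\mu(w)\lesssim\ell(Q_0)^n.
\]
By Chebyshev's inequality, the sum is bounded by a constant on half of $\Sigma$. Since $Q_0$ was arbitrary, Lemma \ref{l:JN} completes the proof.
\end{proof}

\section{BGL implies UR}\label{s:converse}

\subsection{Main result}

\begin{prop}\label{p:converse}
If $X$ is Ahlfors $n$-regular, then $\xi(x,r/2)\lesssim b\beta_1(x,r)^{1/(2n+1)}$.
\end{prop}

Since $b\beta_1\le b\beta_q$, this and Chebyshev's inequality show that BGL$(p,q)$ implies the BWGL. Theorem \ref{t:B} (2) then follows from Theorem \ref{t:BHS}.

\subsection{From averages to pointwise estimates}

We rescale so that $r=1$.

\begin{lem}\label{l:rough}
Fix a chart on $B(x,1)$ and $0<\ve\le1/4$. Suppose $y\in X$, $y'\in B(x,3/4)$, and $\delta(y,u),\delta(y',u')\le\ve^{n+1}$. Then $\big|d(y,y')-\|u-u'\|\big|\lesssim\ve$.
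\end{lem}

\begin{proof}
Since $\mu(B(y',\ve))\gtrsim\ve^n$, some $z\in B(y',\ve)$ satisfies
\[
\big|d(y,z)-\|u-\vp(z)\|\big|+\big|d(y',z)-\|u'-\vp(z)\|\big|\lesssim\ve.
\]
The second term shows that $\|u'-\vp(z)\|\lesssim\ve$. The first then gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:converse}]
Suppose $\ve\le1/4$ and some chart makes \eqref{e:beta}, with $q=1$, smaller than $c\ve^{2n+1}$. If $c$ is small, each $y\in B(x,1/2)$ is within $\ve$ of a point $y^*$ with $\delta(y^*,\vp(y^*))\le\ve^{n+1}$. By Lemma \ref{l:rough}, the map $\tilde\vp(y)=\vp(y^*)-\vp(x^*)$ changes distances by $O(\ve)$.

Let $\|w\|\le1/2-C\ve$. By the second term of \eqref{e:beta}, there are $u$ within $\ve$ of $w+\vp(x^*)$ and $y\in X$ with $\delta(y,u)\le\ve^{n+1}$. If $C$ is large, Lemma \ref{l:rough} with $y'=x^*$ gives $y\in B(x,1/2)$. The same lemma with $y'=y^*$ gives $\|w-\tilde\vp(y)\|\lesssim\ve$. By Remark \ref{r:xi}, $\xi(x,1/2)\lesssim\ve$. As $\xi\lesssim1$ always, the proposition follows.
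\end{proof}

\section{Examples}\label{s:examples}

The first two examples prove Theorem \ref{t:B} (3) and the last assertion of Theorem \ref{t:D}. The third proves Theorem \ref{t:E}. Throughout, $n\geq2$.

\subsection{The condition $1/q>1/p-1/n$ is necessary}

We use a variant of the fat Sierpi\'nski carpet. Choose large odd integers $M_m$, $m\geq1$, with $M_m^n\sim m\log^2(m+1)$, so that
\[
\sum_m3^nM_m^{-n}\le\tfrac12\qquad\text{and}\qquad\sum_mM_m^{-n}\log M_m=\infty.
\]
Start with the unit cube, of side $s_1=1$. Divide each cube of generation $m$ into closed cubes of side $s_{m+1}=s_m/M_m$. Discard the $3^n-1$ neighbours of the central one, and keep the rest as generation $m+1$. Let $X\subseteq\R^n$ be the limit set. It fills at least half of each cube kept, and only boundedly many children of a cube are discarded. It follows that $|X\cap B(x,r)|\gtrsim r^n$ for $x\in X$ and $r<\diam X$. So $X$ is UR.

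Fix a cube of generation $m$ with centre $x_0$. Let $s=s_{m+1}$, and let $H$ be the part of $X$ in the central child. Then $\dist(H,X\setminus H)\geq s$. Suppose $Cs\le r\le s_m$ and $x\in X\cap B(x_0,r/2)$, so that $B=B(x,r)$ contains $H$ and $\mu(B\setminus H)\gtrsim r^n$. We claim that
\begin{equation}\label{e:moat}
b\beta_q(x,r)\gtrsim(s/r)^{1+n/q}\qquad\text{and}\qquad\xi(x,r)\gtrsim s/r.
\end{equation}

Let $y\in H$ and $y'\in X\setminus H$, and let $\Pi$ be their bisecting hyperplane. For $z\in B$,
\[
\big||y-z|-|y'-z|\big|=\frac{2|y-y'|\dist(z,\Pi)}{|y-z|+|y'-z|}\gtrsim\frac sr\dist(z,\Pi).
\]
The average of $\dist(z,\Pi)$ over $B$ is at least a constant times $r$. So there is $c_1>0$ such that, for every chart and every $u$,
\[
\delta(y,u)+\delta(y',u)\geq3c_1s/r.
\]
Hence the closed sets
\[
\{u:\inf_{y\in H}\delta(y,u)\le c_1s/r\}\qquad\text{and}\qquad\{u:\inf_{y\in X\setminus H}\delta(y,u)\le c_1s/r\}
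\]
are disjoint. Suppose \eqref{e:beta} were a small multiple of $(s/r)^{1+n/q}$. Its first term would show that both sets meet $B_{\|\cdot\|}(0,2r)$. Its second term and the Lipschitz bound on $\delta(X,\cdot)$ would show that they cover this ball. This contradicts connectedness. Similarly, if $\xi(x,r)<s/(4r)$, the closed $s/4$-neighbourhoods of $\vp(H)$ and $\vp(B\setminus H)$ would disconnect $B_{\|\cdot\|}(0,r)$. This proves \eqref{e:moat}.

Now let $1/q\le1/p-1/n$, that is, $p(1+n/q)\le n$. There are at least $s_m^{-n}/2$ cubes of generation $m$, so
\begin{align*}
\int_0^1\int_Xb\beta_q^p\,d\mu\frac{dr}r&\gtrsim\sum_ms_m^{-n}\int_{Cs_{m+1}}^{s_m}r^n\Big(\frac{s_{m+1}}r\Big)^n\frac{dr}r\\
&=\sum_mM_m^{-n}\log\frac{M_m}C=\infty.
\end{align*}
The same computation applies to $\xi^n$.

\subsection{The condition $p\geq2$ is necessary}

Let $h\colon\R\to\R$ be $\frac1{10}$-Lipschitz. Put $f_i(y)=y_i$ for $1\le i\le n$, and $f_0(y)=\frac34(y_1+y_2)+h(y_1)$. Let $X$ be $\R^n$ with the metric
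\[
d(y,z)=\max_{0\le i\le n}|f_i(y)-f_i(z)|.
\]
Since $|y-z|_\infty\le d(y,z)\le2|y-z|_\infty$, the space $X$ is UR.

\begin{lem}\label{l:graph}
There is $c'>0$ such that
\[
b\beta_1(x,r)\gtrsim\frac1{r^2}\inf_{A\text{ affine}}\int_{|t-x_1|\le c'r}|h(t)-A(t)|\,dt.
\]
\end{lem}

\begin{proof}
By translating and rescaling, assume $x=0$, $r=1$ and $h(0)=0$. Put $w_0=\be_1+\be_2$, and $w_i=\be_i$ for $i\geq1$. For increments near $\pm w_i$, the maximum defining $d$ is attained at $i$. So there is a constant $c>0$ such that the balls $Z_i^\pm=B(\pm w_i/2,c)$ lie in $B(0,1)$ and
\[
d(y,z)=\pm(f_i(z)-f_i(y))\qquad\text{for }y\in B(0,c),\ z\in Z_i^\pm.
\]
Take a chart, and let $\beta$ be the value of \eqref{e:beta} for $q=1$. We may assume that $\beta$ is small. The functions
\[
\Lambda_i^\pm(u)=\fint_{Z_i^\pm}\big(\|u-\vp(z)\|\mp f_i(z)\big)d\mu(z)
\]
are convex and $1$-Lipschitz, are $O(1)$ on $B_{\|\cdot\|}(0,3)$, and satisfy
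\begin{equation}\label{e:Lambda}
|\Lambda_i^\pm(u)\pm f_i(y)|\lesssim\delta(y,u)\qquad\text{for }y\in B(0,c).
\end{equation}
Let $\ve$ be a small constant. Choose $x^*\in B(0,\ve)$ with $\delta(x^*,\vp(x^*))\le\ve^{n+1}$, and put $u_0=\vp(x^*)$. By Lemma \ref{l:rough},
\begin{equation}\label{e:centre}
\big|d(y,0)-\|u-u_0\|\big|\le c/8\qquad\text{whenever }\delta(y,u)\le\ve^{n+1}.
\end{equation}

Let $U=B_{\|\cdot\|}(u_0,c/2)$ and $U'=B_{\|\cdot\|}(u_0,c/4)$. On $U$ we have $|\Lambda_i^++\Lambda_i^-|\lesssim\delta(X,\cdot)$. This follows from \eqref{e:Lambda} and \eqref{e:centre} where $\delta(X,u)<\ve^{n+1}$, and is trivial elsewhere. The supremum of the modulus of a convex function over $U'$ is controlled by its average over $U$. So $|\Lambda_i^++\Lambda_i^-|\lesssim\beta$ on $U'$.

Let $A_i^\pm\le\Lambda_i^\pm$ be affine, with equality at $u_0$. The affine function $A_i^++A_i^-$ is at most $C\beta$ on $U'$ and at least $-C\beta$ at the centre, so it is $O(\beta)$ on $U'$. Thus $0\le\Lambda_i^+-A_i^+\lesssim\beta$ on $U'$. Using \eqref{e:Lambda} and \eqref{e:centre} as before, we obtain
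\[
|f_i(y)+A_i^+(\vp(y))|\lesssim\beta+\delta(y,\vp(y))\qquad\text{for }y\in B(0,c/8).
\]
There are $n+1$ affine functions $A_i^+$ on $\R^n$, so some combination $\sum c_iA_i^+$ with $\max|c_i|=1$ is constant. Hence $\sum c_if_i$ is within $O(\beta)$ of a constant in $L^1(B(0,c/8))$. Since $f_1,\dots,f_n$ are the coordinates and $\beta$ is small, this forces $|c_0|\gtrsim1$. So $h(y_1)$ is within $O(\beta)$ of an affine function in $L^1(I_{c/16})$. Fubini's theorem finishes the proof.
\end{proof}

It remains to choose $h$, which we do by a standard stopped martingale. Take a decreasing positive sequence $(a_k)_{k\geq0}$ with $\sum a_k^2\le1/2$ and $\sum a_k^p=\infty$ for all $p<2$. Let $K$ be a large even integer, and define
\[
g_0=0,\qquad g_{k+1}(t)=g_k(t)+a_k\operatorname{sgn}\big(\sin(2\pi K^kt)\big)\mathbf 1_{\{|g_k(t)|\le1\}}.
\]
Then $|g_k|\le2$, and $g_k$ is almost everywhere constant on each $K$-adic interval of length $K^{-k}$. The increments are orthogonal. So $g_k$ converges in $L^2_{\mathrm{loc}}$ to some $g$, and $|g_k|\le1$ on at least half of $[0,1]$. Let $h(t)=\frac1{20}\int_0^tg$.

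Let $J$ be a $K$-adic interval of length $K^{-k}$ on which $|g_k|\le1$. On $J$, the function $20h$ is the sum of an affine function, a tent of height $a_kK^{-k}/2$, and an error of size at most $a_kK^{-k-1}$. If $K$ is large, its distance in $L^1(J)$ from the affine functions is at least a constant times $a_kK^{-2k}$. By Lemma \ref{l:graph}, $b\beta_1(x,r)\gtrsim a_k$ whenever $x_1\in J$ and $K^{-k}\le c'r\le2K^{-k}$. Since $\sum a_k^p=\infty$, the space $X$ fails BGL$(p,q)$ for all $p<2$ and all $q$.

\subsection{Proof of Theorem \ref{t:E}}

A norm can be increased by a factor $1+\ve$ in about $\ve^{-(n-1)/2}$ separate steps, one for each small cap of directions. We carry out each step at its own scale, and show that each step forces $\alpha\gtrsim\ve$.

Choose $\ve_m\sim1/(m\log^2(m+1))$ with $\sum\ve_m\le1/100$. Put $\lambda_1=1$ and $\lambda_{m+1}=(1+\ve_m)\lambda_m$. For each $m$, choose $K_m\sim\ve_m^{-(n-1)/2}$ unit vectors $w_{m,1},\dots,w_{m,K_m}$ spanning lines at mutual angles at least $3\sqrt{\ve_m}$. List the norms
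\[
\lambda_m\max\Big\{|v|,\ (1+\ve_m)\max_{1\le l\le i}|w_{m,l}\cdot v|\Big\},\qquad m\geq1,\ 0\le i\le K_m,
\]
in lexicographic order of $(m,i)$, the empty maximum being $0$. This gives a sequence $|\cdot|\le N_0\le N_1\le\dots\le2|\cdot|$. Let $X$ be $\R^n$ with the metric
\[
d(y,y+v)=\max\Big\{|v|,\ \sup_k\min\{N_k(v),100^{-k}\}\Big\}.
\]
It is translation invariant and lies between $|v|$ and $2|v|$.

\begin{lem}\label{l:alpha}
If $N_k$ corresponds to $(m,i)$ with $i\geq1$, then $\alpha(x,r)\gtrsim\ve_m$ for all $x$ and all $r$ with $10\le100^kr\le20$.
\end{lem}

Theorem \ref{t:E} follows, because $\sum_mK_m\ve_m^p=\infty$ when $p-(n-1)/2<1$.

\begin{proof}[Proof of Lemma \ref{l:alpha}]
Write $\ve=\ve_m$ and $w=w_{m,i}$, and take $x=0$. Multiply distances by $100^k$ and coordinates by $100^k\lambda_m$, and divide the norms by $\lambda_m$. Then $10\le r\le20$, and for $|v|\le50$,
\begin{equation}\label{e:d}
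\begin{gathered}
|v|\le d(y,y+v)\le2|v|,\\
\min\{N_k(v),1\}\le d(y,y+v)\le\max\{N_{k-1}(v),1\}.
\end{gathered}
\end{equation}

Call $(y,z)$ \textit{special} if $v=z-y$ satisfies $|v-\frac32w|\le\sqrt\ve/2$. Then $w\cdot v\geq(1-\ve/9)|v|$, while $v$ makes an angle of at least $2\sqrt\ve$ with the lines spanned by the other $w_{m,l}$. So $N_k(v)\geq|v|+\ve$ and $N_{k-1}(v)=|v|$. By \eqref{e:d}, $d(y,z)=|z-y|$. If a point $o\in X$ has $d(y,o),d(o,z)<1$, then \eqref{e:d} also gives
\begin{equation}\label{e:nomid}
d(y,o)+d(o,z)\geq N_k(o-y)+N_k(z-o)\geq d(y,z)+\ve.
\end{equation}
Thus special pairs have no approximate midpoints in $X$. We show that their midpoints in a nearby normed space would fill a set of definite measure.

Let $\eta$ be a small constant, and suppose that the supremum in \eqref{e:alpha} is at most $\eta^2\ve$ for some $Z,V,c$. Let $\chi=\min\{1,(9-d_Z(\cdot,x))_+\}$. Testing with $\chi$ gives $c\gtrsim1$. Testing with $\frac12\chi\min\{1,\dist(\cdot,V)\}$ and $\frac12\chi\min\{1,\dist(\cdot,X)\}$ then gives
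\begin{align}
\mu\{y\in B_X(x,8):\dist(y,V)\geq\eta\ve\}&\lesssim\eta,\label{e:a1}\\
\calH^n\{u\in V\cap B_Z(x,8):\dist(u,X)\geq\eta\ve\}&\lesssim\eta.\label{e:a2}
\end{align}
Let $A=\{y\in X:\dist(y,V)<\eta\ve\}$. For $y\in A$, choose $\vp(y)\in V$ within $\eta\ve$ of $y$.

Consider the cubes $P$ of a grid of side $s=\sqrt\ve/(2\sqrt n)$ which lie in the Euclidean unit ball. By \eqref{e:a1}, at least half of them satisfy $|A\cap P|\geq|P|/2$ and admit a point $z_P\in A\cap(P+\frac32w)$. For such $P$, every pair $(y,z_P)$ with $y\in P$ is special. Let $U_P\subseteq V\cap B_Z(x,8)$ be the union of the balls in $V$ of radius $\ve/10$ centred at
\[
\tfrac12(\vp(y)+\vp(z_P)),\qquad y\in A\cap P.
\]
The set $A\cap P$ contains at least a constant times $(s/\ve)^n$ points which are $\ve$-separated, and the corresponding centres are $\ve/4$-separated. So $\calH^n(U_P)\gtrsim s^n$.

If $u\in U_P$ lies in the ball corresponding to $y$, then
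\begin{equation}\label{e:mid}
d_Z(y,u),\ d_Z(u,z_P)\le\tfrac12|z_P-y|+\ve/5.
\end{equation}
By \eqref{e:nomid}, this implies $\dist(u,X)\geq\ve/5$.

Finally, the sets $U_P$ have bounded overlap. Suppose $u\in U_P\cap U_{P'}$, with special pairs $(y,z)$ and $(y',z')$. Put $a=(z-y)/2$, $a'=(z'-y')/2$ and $h=(y'+z'-y-z)/2$. Then $z'-y=a+a'+h$ and $z-y'=a+a'-h$. By \eqref{e:d} and \eqref{e:mid}, both vectors have length at most $|a|+|a'|+\ve$. The parallelogram law gives
\[
|h|^2\le(|a|+|a'|+\ve)^2-|a+a'|^2\le|a-a'|^2+C\ve\lesssim\ve.
\]
Hence $|y-y'|\lesssim s$, which leaves boundedly many choices of $P'$ for each $P$.

Therefore $\calH^n(\bigcup_PU_P)\gtrsim1$. For small $\eta$ this contradicts \eqref{e:a2}.
\end{proof}

\end{document}
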